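\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dbars}{\bar\partial^*}
\newcommand{\Om}{\Omega}
\newcommand{\Omb}{\overline\Omega}
\newcommand{\vt}{\vartheta}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\opL}{\mathcal L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\normm}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Rre}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Global Gevrey regularity for the $\bar\partial$-Neumann problem on convex domains}
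\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Gevrey classes $G^s$, $s>1$, in which the $\dbar$-Neumann problem is globally regular on all convex domains. If $s\geq 2$ and a bounded domain in $\C^n$ has a $G^s$ defining function that is plurisubharmonic on the boundary, then its $\dbar$-Neumann operators, canonical solution operators, and Bergman projections preserve $G^s(\Omb)$. No finite type hypothesis is made, and the boundary may contain analytic discs. As an application, biholomorphisms between such domains are $G^s$ up to the boundary. The proof uses norms built from rational functions of a tangential derivative and controls, in these norms, the angle between the two summands of the Hodge decomposition. We end with real analytic convex domains in $\C^2$ which show that the result is false for every $1<s<2$.
\end{abstract}

\maketitle

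\section{Introduction}

In this paper, we prove that the $\dbar$-Neumann problem on a bounded convex domain with $G^s$ boundary is globally regular in the Gevrey class $G^s$ whenever $s\geq2$, and that $2$ is the smallest number with this property. The exponent depends on neither the dimension nor the type of the boundary points. The positive result holds, more generally, when there is a defining function that is plurisubharmonic on the boundary.

Boas and Straube \cite{BoSt91} proved global $C^\infty$ regularity under the latter hypothesis, and Chen \cite{Che91} treated convex domains in $\C^2$ independently. Pseudoconvexity alone does not suffice, by the work of Barrett \cite{Bar92} and Christ \cite{Chr96a} on worm domains. In the real analytic category, global regularity is known on strictly pseudoconvex domains \cite{DeTa76} and in the presence of suitable symmetries \cite{Che88}. However, Christ \cite{Chr96b} found a real analytic pseudoconvex domain whose Szeg\"o projection does not preserve analyticity, and Tolli \cite{Tol98} showed that global analytic regularity for $\dbar_b$ can fail on a convex domain. Christ and Li \cite{ChLi95} expected a similar failure for the Bergman projection. See \cite{Chr99} for a survey.

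These results leave open where, between $C^\omega$ and $C^\infty$, the Boas--Straube theorem ceases to hold. To our knowledge, the only general Gevrey results that apply to convex domains come from subelliptic estimates, as in the work of Tartakoff \cite{Tar73} and Derridj \cite{Der77}. The exponent obtained in that way tends to infinity as the subelliptic gain tends to zero. It is therefore not uniform even among real analytic convex domains, and nothing is obtained when there is a point of infinite type.

From \cite{BoSt91} we take the observation that plurisubharmonicity lets the Levi form control the normal component of certain commutators. Boas and Straube then choose a new vector field for each Sobolev order. We keep the vector field fixed as the order $k$ grows, and we use their observation to gain half a derivative. This gain absorbs the factor $k$ in the commutator at frequencies above $k^2$, which is the reason for the exponent $2$. We organize the estimates by conjugating with a weight, in the spirit of Berndtsson and Charpentier \cite{BeCh00}, although our weights are functions of the vector field. In the counterexample, the obstruction is a complex zero of a model symbol, as in \cite{Kis91,Bar92,Chr96b}. We detect it with the index of a Wiener--Hopf operator.

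The argument runs as follows. Our basic estimate, Proposition \ref{prop:basic}, says that conjugation by a weight $W$ changes $\dbars$ by an operator that is small relative to the energy form. It follows that $W$ moves $\ker\dbar$ only slightly, and a continuity argument shows that the same is true of $(\ker\dbar)^\perp$. This gives weighted bounds that are uniform in $k$. We then vary the vector field to recover all derivatives along the boundary.

Section \ref{sec:defs} contains notation and the facts that we quote. In Section \ref{sec:fields}, we construct the vector fields and compute their commutators. Section \ref{sec:basic} is devoted to the basic estimate. We prove Theorem \ref{thm:weighted} in Section \ref{sec:weighted} and deduce Theorem \ref{thm:main} in Section \ref{sec:main}. The examples are in Section \ref{sec:examples}. We now state the main results.

\begin{thm}\label{thm:main}
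Let $s\geq2$, and let $\Om\subset\C^n$, $n\geq2$, be a bounded domain with a defining function of class $G^s$ that is plurisubharmonic on the boundary. For example, $\Om$ may be any bounded convex domain with $G^s$ boundary. Then the following hold for $1\leq q\leq n$:
\begin{enumerate}
\item The $\dbar$-Neumann operator $N_q$ maps $G^s_{0,q}(\Omb)$ into itself;
\item The canonical solution operators $\dbars N_q$ and $\dbar N_q$ map $G^s_{0,q}(\Omb)$ into $G^s_{0,q-1}(\Omb)$ and $G^s_{0,q+1}(\Omb)$, respectively;
\item The Bergman projection $P_{q-1}$ maps $G^s_{0,q-1}(\Omb)$ into itself;
\item Every biholomorphism from $\Om$ onto another domain satisfying the same hypotheses extends to a $G^s$ diffeomorphism of the closures.
\end{enumerate}
\end{thm}

We derive Theorem \ref{thm:main} from a weighted estimate. It involves a family of self-adjoint first order operators $A$, which we call \emph{admissible} (Definition \ref{defn:admissible}). Each of them differentiates along the boundary, transversally to the complex tangent space. For $f\in\Dom(A^k)$, put $\normm{f}_{k,R}=\|(A+iR)^kf\|$.

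\begin{thm}\label{thm:weighted}
Let $s$ and $\Om$ be as in Theorem \ref{thm:main}. There are constants $C$ and $\Lambda$ so that for every admissible $A$, every integer $k\geq1$, every $R\geq\Lambda k^s$, and $1\leq q\leq n$, the following operators map $\Dom(A^k)$ into $\Dom(A^k)$ with norm at most $C$ with respect to $\normm{\cdot}_{k,R}$:
\begin{enumerate}[i.]
\item The Bergman projection $P_{q-1}$;
\item The canonical solution operators $\dbars N_q$ and $\dbar N_q$;
\item The $\dbar$-Neumann operator $N_q$.
\end{enumerate}
\end{thm}

The last theorem shows that the restriction $s\geq2$ is needed, even for real analytic boundaries.

\begin{thm}\label{thm:sharp}
For each integer $m\geq2$, the set
\[
\Om_m=\big\{(z,w)\in\C^2: |w|^2+(1-\Rre w)|z|^2+|z|^{2m}<1\big\}
\]
is a bounded convex domain with real analytic boundary. There is a function $f\in C_c^\infty(\Om_m)$, belonging to $G^s$ for every $s>1$, such that
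\[
P_0f\notin G^s(\overline{\Om_m})\qquad\text{for all } s<\frac{2m}{m+1}.
\]
In particular, neither $P_0$ nor $N_1$ preserves $G^s(\overline{\Om_m})$ when $1<s<2m/(m+1)$.
\end{thm}

\section{Definitions and Notation}\label{sec:defs}

\subsection{Gevrey classes}
For $s\geq1$, a function $f\in C^\infty(\Omb)$ belongs to $G^s(\Omb)$ if $\sup|\p^\beta f|\leq C^{|\beta|+1}|\beta|!^s$ for some $C$ and all $\beta$. By the Sobolev inequality, $L^2$ norms may be used in place of the supremum. We use the following standard facts for $s>1$.
\begin{enumerate}[(G1)]
\item The class $G^s$ contains cutoff functions and is closed under products, derivatives, and composition. The implicit function theorem holds in $G^s$, and solutions of ordinary differential equations with $G^s$ data are $G^s$ in time, initial values, and parameters \cite{Kom79,Kom80}.
\item If $D$ is a first order system with coefficients in $G^s(\Omb)$ and $f\in G^s(\Omb)$, then $\sup|D^jf|\leq C^{j+1}j!^s$. The constant depends only on the Gevrey bounds for $f$ and the coefficients.
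\item If $b\Om$ is of class $G^s$, $u\in C^\infty(\Omb)$, $\Delta u\in G^s(\Omb)$, and $u|_{b\Om}\in G^s(b\Om)$, then $u\in G^s(\Omb)$ \cite[Chapter 8, Section 1]{LiMa73}.
\end{enumerate}

\subsection{The defining function}
\begin{defn}
A defining function $\rho$ for $\Om$ is \emph{plurisubharmonic on the boundary} if the matrix $\rho_{j\bar k}=\p^2\rho/\p z_j\p\bar z_k$ is positive semidefinite on all of $\C^n$ at every point of $b\Om$.
\end{defn}

Such a domain is pseudoconvex. If $\Om$ is convex with $G^s$ boundary, then its Minkowski functional with respect to an interior point is convex, and it is $G^s$ near $b\Om$ by (G1). Subtracting $1$ and modifying the result away from $b\Om$ produces a defining function of the required kind. From here through Section \ref{sec:main}, $s$, $\Om$, and $\rho$ are as in Theorem \ref{thm:main}.

\subsection{The $\dbar$-Neumann problem}
Our reference for this subsection is \cite[Chapter 2]{Str10}. We take $d\bar z_1,\dots,d\bar z_n$ to be orthonormal, and vector fields act on forms through the coefficients in this basis. The norms of $L^2(\Om)$, $H^1(\Om)$, and $L^2(b\Om)$ are $\|\cdot\|$, $\|\cdot\|_1$, and $\|\cdot\|_b$. Let $\iota_j$ be the pointwise adjoint of $d\bar z_j\wedge{}$. The formal adjoint of $\dbar$ is $\vt=-\sum_j\iota_j\,\p/\p z_j$. For $1\leq q\leq n$, set
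\[
\D_q=\Big\{u\in H^1_{0,q}(\Om):\sum_j\frac{\p\rho}{\p z_j}\iota_ju=0\text{ on }b\Om\Big\},
\qquad \|u\|_Q^2=\|\dbar u\|^2+\|\dbars u\|^2.
\]
Then $\dbars=\vt$ on $\D_q$, and $\D_q$ is dense in $\Dom(\dbar)\cap\Dom(\dbars)$ in the graph norm. Write
\[
\|\overline\nabla u\|^2=\sum_j\Big\|\frac{\p u}{\p\bar z_j}\Big\|^2,
\qquad \opL(u)=\sum_{j,k}\rho_{j\bar k}\la\iota_ju,\iota_ku\ra.
\]
The Morrey--Kohn identity and H\"ormander's estimate give
\begin{equation}\label{eqn:MKH}
\|u\|^2+\|\overline\nabla u\|^2+\int_{b\Om}\opL(u)\,d\sigma\leq C\|u\|_Q^2,\qquad u\in\D_q.
\end{equation}

The $\dbar$-Neumann operator $N_q$ is the bounded inverse of $\dbar\dbars+\dbars\dbar$, and $P_q$ is the orthogonal projection of $L^2_{0,q}(\Om)$ onto $\ker\dbar$. The operator $\dbars$ has closed range. Put $S_q=\dbars N_q$ and $S_{n+1}=0$. Then $S_qf$ is orthogonal to $\ker\dbar$, and
\begin{equation}\label{eqn:Hodge}
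\dbar S_q=P_q,\qquad \dbar N_q=S_{q+1}^*,\qquad N_q=S_q^*S_q+S_{q+1}S_{q+1}^*.
\end{equation}
Also, $P_{q-1}=I-S_q\dbar$ on $\Dom(\dbar)$.

\subsection{Integration by parts}
Let $[w]=\|w\|+\|\overline\nabla w\|+\|w\|_b$. If $D$ is any first order operator with smooth coefficients, then
\begin{equation}\label{eqn:half}
|(Dw,w')|\leq C[w][w'],\qquad w,w'\in H^1(\Om).
\end{equation}
To see this, leave the barred derivatives on $w$ and move the unbarred ones onto $w'$, where they become barred.

Call a first order operator \emph{good} if it is a combination, with smooth matrix coefficients, of the identity, the $\p/\p\bar z_j$, and $(1,0)$-vector fields tangent to $b\Om$. For a field $Y$ of the last kind, two integrations by parts give $\|Yw\|^2\leq\|\bar Yw\|^2+C\|w\|\|w\|_1$. Hence a good operator $G$ satisfies
\begin{equation}\label{eqn:good}
\|Gu\|^2\leq C\big(\|u\|_Q^2+\|u\|\|u\|_1\big),\qquad u\in\D_q.
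\end{equation}
Compare \cite{BoSt91} and \cite[Lemma 5.6]{Str10}.

\section{Vector Fields and Commutators}\label{sec:fields}

\subsection{Admissible operators}
Let $r$ be the signed distance to $b\Om$, negative in $\Om$. By (G1), it is $G^s$ in a collar $\{|r|<r_0\}$, where we may also assume that $\nabla\rho\neq0$. In the collar, define
\[
\omega=2\dbar r,\qquad L=2\sum_j\frac{\p r}{\p\bar z_j}\frac{\p}{\p z_j},\qquad
Y_j=\frac{\p}{\p z_j}-2\frac{\p r}{\p z_j}L,\qquad T=\frac{i}{|\nabla\rho|}(L-\bar L).
\]
Then $|\omega|=1$, $Lr=\frac12$, and $Y_jr=Tr=0$. Let $\iota=2\sum_j(\p r/\p z_j)\iota_j$ be the adjoint of $\omega\wedge{}$. The boundary condition in $\D_q$ reads $\iota u=0$, and
\begin{equation}\label{eqn:theta}
\vt=-\iota L-\sum_j\iota_jY_j.
\end{equation}

Fix a real $G^s$ cutoff $\chi(r)$ that is supported in the collar and equals $1$ near $b\Om$. For $t=(t_0,c)\in\R\times\C^n$, consider the real vector field
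\[
X=X_t=\chi(r)\Big(t_0T+\sum_j(c_jY_j+\bar c_j\bar Y_j)\Big).
\]
These fields annihilate $r$, and they span the tangent space of $b\Om$ at each point.

We add a term of order zero to $X$ so that it respects the boundary condition. Let $\eta=X\omega$. Since $\la\omega,\eta\ra$ is purely imaginary, the map
\[
\Gamma v=\la v,\eta\ra\omega-\la v,\omega\ra\eta-\la\omega,\eta\ra\la v,\omega\ra\omega
\]
is skew-Hermitian on $(0,1)$-forms, and $\Gamma\omega=-\eta$. Extend $\Gamma$ to all $(0,q)$-forms as a derivation, with $\Gamma=0$ on functions, and set
\[
A_t=-i\big(X+\Gamma+\tfrac12\dv X\big).
\]
This operator has $G^s$ coefficients and scalar principal symbol, and it is real linear in $t$. It is formally self-adjoint and commutes with $r$ and $\omega\wedge{}$, so it also commutes with $\iota$.

\begin{defn}\label{defn:admissible}
The operator $A=A_t$ is \emph{admissible} if $t_0=1$ and $|c|\leq1$.
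\end{defn}

From now on $A$ is admissible. Since $c$ ranges over a compact set, all constants below are independent of the choice of $A$.

Transport along the flow of $X$ defines a unitary group $e^{i\tau A}$ on $L^2_{0,q}(\Om)$. The group preserves $C_c^\infty(\Om)$, which is therefore a core for its generator. Thus $A$ is self-adjoint, and its domain consists of those $w\in L^2$ for which the distribution $Aw$ lies in $L^2$. The group also preserves $H^1$ and $\D_q$, with norm at most $Ce^{C|\tau|}$ on $H^1$. Writing the resolvent as a Laplace transform of the group, we see that
\begin{equation}\label{eqn:preserve}
(A+iR)^{-1}\text{ preserves }H^1\text{ and }\D_q\text{ when }R\in\R\text{ and }|R|\text{ is large}.
\end{equation}

On $b\Om$ we have $\p\rho(X)=i/2$. Consequently, every smooth vector field $V$ on $\Omb$ can be written as
\begin{equation}\label{eqn:split}
V=a_VX+\text{a good operator},\qquad a_V=-2i\,\p\rho(V).
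\end{equation}
Together with \eqref{eqn:MKH} and \eqref{eqn:good}, this implies
\begin{equation}\label{eqn:H1}
\|u\|_1\leq C\big(\|u\|_Q+\|Au\|\big),\qquad u\in\D_q.
\end{equation}

\subsection{Commutators with $\dbar$ and $\vt$}
Define $E_0=\dbar$, $F_0=\vt$, $E_{j+1}=[A,E_j]$, and $F_{j+1}=[A,F_j]$. All of these operators have order at most one.

\begin{lemma}\label{lem:comm}
There is a constant $C$ with the following properties.
\begin{enumerate}[(i)]
\item For $j\geq1$ and $w\in H^1$, we have $\|E_jw\|+\|F_jw\|\leq C^jj!^s\|w\|_1$.
\item $F_1=\alpha A+G$, where $G$ is good and $\alpha$ is a smooth matrix such that $[\alpha u]\leq C\|u\|_Q$ for all $u\in\D_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $F\mapsto[A,F]$ acts on the coefficients of a first order operator $F$ as a first order system with $G^s$ coefficients. Thus (i) follows from (G2).

For (ii), recall that $[A,\iota]=0$ and that $[A,\iota_j]$ has order zero. By \eqref{eqn:theta} and \eqref{eqn:split}, $F_1=\alpha A+G$ with $G$ good and
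\[
\alpha=-a_{[X,L]}\,\iota-\sum_ja_{[X,Y_j]}\,\iota_j\quad\text{on }b\Om.
\]
The fields $X$ and $Y_j$ are tangent to $b\Om$, and the functions $\p\rho(X)$ and $\p\rho(Y_j)$ are constant there. Hence $\p\rho([X,Y_j])=\p\dbar\rho(X,Y_j)$ on $b\Om$. Let $\sum_k\zeta_k\,\p/\p z_k$ be the $(1,0)$ part of $X$. At a boundary point where $\iota u=0$, the multiples of $L$ in the $Y_j$ contribute nothing, and we obtain
\[
|\alpha u|^2=4\Big|\sum_{j,k}\rho_{j\bar k}\bar\zeta_k\,\iota_ju\Big|^2
\leq4\Big(\sum_{j,k}\rho_{j\bar k}\zeta_j\bar\zeta_k\Big)\opL(u).
\]
The last step is the Cauchy--Schwarz inequality for the semidefinite form $(\rho_{j\bar k})$. Now \eqref{eqn:MKH} bounds $\|\alpha u\|_b$, as well as $\|\alpha u\|$ and $\|\overline\nabla(\alpha u)\|$, by $C\|u\|_Q$.
\end{proof}

\section{The Basic Estimate}\label{sec:basic}

Let $\Lambda$ be a large constant. For $k\geq1$, let $\W_k$ be the set of operators
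\[
W=(A+iR)^k(A+iR')^{-k},
\]
where $R$ and $R'$ are real numbers of the same sign and $|R|,|R'|\geq\Lambda k^s$. Each $W$ is bounded and invertible on $L^2$, and $\W_k$ is closed under inverses and adjoints. Since
\[
(A+iR)(A+iR')^{-1}=I+i(R-R')(A+iR')^{-1},
\]
it follows from \eqref{eqn:preserve} that $W$ preserves $H^1$ and $\D_q$.

\begin{prop}\label{prop:basic}
If $\Lambda$ is sufficiently large, then for all $k\geq1$, $W\in\W_k$, $1\leq q\leq n$, and $u\in\D_q$,
\[
\|W\vt W^{-1}u-\vt u\|\leq\tfrac14\|u\|_Q.
\]
\end{prop}

The proof rests on estimates for a single resolvent. Let $B=A+iR$ with $|R|$ large, and let $F$ be a first order operator with smooth coefficients. If $u\in H^1$ and $v=B^{-1}u$, then $v$ and $Av=u-iRv$ lie in $H^1$. Therefore $AFv=FAv+[A,F]v$ lies in $L^2$. Thus $Fv\in\Dom(A)$, and
\begin{equation}\label{eqn:resolvent}
FB^{-1}u=B^{-1}Fu+B^{-1}[A,F]B^{-1}u.
\end{equation}

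\begin{lemma}\label{lem:resolvent}
There is a constant $C$ so that for $|R|$ large and $u\in\D_q$,
\begin{align}
|R|\,\|B^{-1}u\|_Q+\|B^{-1}u\|_1&\leq C\|u\|_Q,\label{eqn:res0}\\
\|F_1B^{-1}u\|+\|B^{-1}F_1u\|&\leq C|R|^{-1/2}\|u\|_Q,\label{eqn:res1}\\
\|F_jB^{-1}u\|+\|B^{-1}F_ju\|&\leq C^jj!^s\|u\|_Q,\qquad j\geq2.\label{eqn:resj}
\end{align}
\end{lemma}

\begin{proof}
Let $v=B^{-1}u$, so that $v$ and $Av$ belong to $\D_q$. On $L^2$ we have $\|B^{-1}\|\leq1/|R|$ and $\|AB^{-1}\|\leq1$. Applying \eqref{eqn:resolvent} to $\dbar$ and $\vt$, and using \eqref{eqn:H1}, we get
\[
|R|\,\|v\|_Q\leq\|u\|_Q+C\|v\|_1,\qquad \|v\|_1\leq C\big(\|v\|_Q+\|u\|\big).
\]
For $|R|$ large, these inequalities give \eqref{eqn:res0}. It follows also that $\|Av\|_Q\leq C\|u\|_Q$.

Next write $F_1v=\alpha Av+Gv$ as in Lemma \ref{lem:comm}. By \eqref{eqn:good} and \eqref{eqn:res0},
\[
\|Gv\|^2\leq C|R|^{-1}\|u\|_Q^2.
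\]
The commutator $[\alpha,A]$ has order zero. Hence \eqref{eqn:half} and Lemma \ref{lem:comm}(ii) yield
\begin{align*}
\|\alpha Av\|^2&=\big(A(\alpha v),\alpha Av\big)+\big([\alpha,A]v,\alpha Av\big)\\
&\leq C\big([\alpha v]+\|v\|\big)[\alpha Av]
\leq C\|v\|_Q\|Av\|_Q\leq C|R|^{-1}\|u\|_Q^2.
\end{align*}
This bounds the first term of \eqref{eqn:res1}. The first term of \eqref{eqn:resj} is bounded by Lemma \ref{lem:comm}(i) and \eqref{eqn:res0}.

Finally, \eqref{eqn:resolvent} gives $B^{-1}F_ju=F_jv-B^{-1}F_{j+1}v$ for $j\geq1$, and
\[
\|B^{-1}F_{j+1}v\|\leq|R|^{-1}C^{j+1}(j+1)!^s\|v\|_1.
\]
Since $j+1\leq2^j$, the remaining two bounds follow after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:basic}]
Put $B=A+iR$, $B_1=A+iR'$, and $V=BB_1^{-1}$, so that $W=V^k$. For $u\in H^1$ and $v=B^{-1}u$, we have
\[
B_1^{-1}F_jB_1v=F_jv-B_1^{-1}F_{j+1}v.
\]
Applying $B$ and using \eqref{eqn:resolvent}, we find that on $H^1$
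\[
VF_jV^{-1}=F_j+F_{j+1}B^{-1}-B_1^{-1}F_{j+1}-B_1^{-1}F_{j+2}B^{-1}.
\]
The resolvents commute with $V$, so iteration gives the finite expansion
\begin{equation}\label{eqn:expansion}
W\vt W^{-1}=\sum_{a,b=0}^k(-1)^b\binom ka\binom kb B_1^{-b}F_{a+b}B^{-a}.
\end{equation}
The term with $a=b=0$ is $\vt$.

Let $R_0=\Lambda k^s$, and consider a term with $a+b=j\geq1$. Group $F_j$ with one adjacent resolvent, choosing the one on its right if $a\geq1$, and apply \eqref{eqn:res1} or \eqref{eqn:resj}. Each of the other $j-1$ resolvents contributes a factor $C/R_0$. For those on the left we use the $L^2$ bound, and for those on the right we use \eqref{eqn:res0}. By Vandermonde's identity,
\[
\|W\vt W^{-1}u-\vt u\|\leq\bigg(\frac{2Ck}{R_0^{1/2}}+\sum_{j=2}^{2k}\binom{2k}{j}C^jj!^s\Big(\frac{C}{R_0}\Big)^{j-1}\bigg)\|u\|_Q.
\]
Because $s\geq2$, the first term in parentheses is at most $2C\Lambda^{-1/2}$. For $2\leq j\leq2k$, we have $j!\leq2(2k)^{j-2}$. Using $s\geq2$ again,
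\[
\binom{2k}{j}j!^s\leq(2k)^jj!^{s-1}\leq2^{s-1}(2k)^{s(j-2)+2}\leq2^{s-1}(2k)^{s(j-1)}.
\]
The sum is therefore at most $2^{s-1}\sum_{j\geq2}C^j(2^sC/\Lambda)^{j-1}$. Both bounds are independent of $k$ and tend to zero as $\Lambda\to\infty$.
\end{proof}

\section{The Proof of Theorem \ref{thm:weighted}}\label{sec:weighted}

Fix $\Lambda$ as in Proposition \ref{prop:basic}, and fix $1\leq q\leq n$. In this section, $K$ is the kernel of $\dbar$ in $L^2_{0,q-1}(\Om)$ and $P=P_{q-1}$. No constant depends on $k$ or $W$.

\subsection{The weighted Hodge decomposition}

\begin{lemma}\label{lem:closed}
If $W\in\W_k$ and $g\in L^2_{0,q-1}(\Om)\cap\Dom(\dbar)$, then
\[
\|(I-P)Wg\|\leq C\|W\dbar g\|+\tfrac14\|Wg\|.
\]
\end{lemma}

\begin{proof}
Every element of $K^\perp$ has the form $\dbars u$ with $\dbar u=0$. The density of $\D_q$ therefore implies that for $w\in L^2_{0,q-1}(\Om)$,
\[
\|(I-P)w\|=\sup\big\{|(w,\vt u)|:u\in\D_q,\ \|u\|_Q\leq1\big\}.
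\]
If $u\in\D_q$, then $W^*u\in\D_q\subset\Dom(\dbars)$, and so
\[
(Wg,\vt u)=(W\dbar g,u)+\big(Wg,\vt u-(W^*)^{-1}\vt W^*u\big).
\]
Estimate the first term with \eqref{eqn:MKH} and the second with Proposition \ref{prop:basic}, applied to $(W^*)^{-1}\in\W_k$.
\end{proof}

\begin{lemma}\label{lem:coclosed}
If $W\in\W_k$ and $v\in K^\perp$, then $\|PWv\|\leq\frac14\|Wv\|$.
\end{lemma}

\begin{proof}
The orthogonal projection onto the closed subspace $WK$ is
\[
P_W=WP(PW^*WP+I-P)^{-1}PW^*.
\]
Lemma \ref{lem:closed} shows that $\|(I-P)P_W\|\leq\frac14$. For orthogonal projections $P,P'$ with $\|(I-P)P'\|=\delta<1$, the norm $\|P-P'\|$ equals either $\delta$ or $1$ \cite[Theorem I.6.34]{Kat76}. Thus
\[
\|P-P_W\|\in[0,\tfrac14]\cup\{1\}\qquad\text{for all }W\in\W_k.
\]
Moving $R'$ to $R$ joins $W$ to $I$ by a norm continuous path in $\W_k$, along which $P_W$ is norm continuous. It follows that $\|P-P_W\|\leq\frac14$ for all $W\in\W_k$.

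Now let $W'=(W^*)^{-1}$. Since $Wv$ is orthogonal to $W'K$, we have $PWv=(P-P_{W'})Wv$, and the lemma follows.
\end{proof}

\subsection{Continuity of the operators}
Let $g\in K$ and $v\in K^\perp$. The two lemmas give
\[
|(Wg,Wv)|\leq|(Wg,PWv)|+|((I-P)Wg,Wv)|\leq\tfrac12\|Wg\|\|Wv\|.
\]
Hence $\|W(g+v)\|^2\geq\frac34\|Wg\|^2$, and so $\|WP_{q-1}W^{-1}\|\leq2$. This holds for $1\leq q\leq n$, and the same bound is trivial for $P_n=I$.

Next let $v=S_qf$. Then $v\in K^\perp$ and $\dbar v=P_qf$, so
\[
\|Wv\|\leq\|PWv\|+\|(I-P)Wv\|\leq\tfrac12\|Wv\|+2C\|Wf\|.
\]
Thus $\|WS_qW^{-1}\|\leq4C$. Replacing $W$ by $(W^*)^{-1}$ and taking adjoints gives the same bound for $S_q^*$. In view of \eqref{eqn:Hodge}, each operator $E$ listed in Theorem \ref{thm:weighted} satisfies
\[
\|WEf\|\leq C\|Wf\|,\qquad W\in\W_k,\ f\in L^2.
\]
Fix $R\geq\Lambda k^s$, multiply this inequality by $(R')^k$, and let $R'\to+\infty$. For real $\lambda$, the quantity $(R')^k|\lambda+iR|^k|\lambda+iR'|^{-k}$ increases to $|\lambda+iR|^k$. If $f\in\Dom(A^k)$, the spectral theorem and monotone convergence now show that $Ef\in\Dom(A^k)$ and $\normm{Ef}_{k,R}\leq C\normm{f}_{k,R}$. \qed

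\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $f\in G^s_{0,q}(\Omb)$ and $u=N_qf$. By the theorem of Boas and Straube \cite{BoSt91}, $u\in C^\infty_{0,q}(\Omb)$. Constants may now depend on $f$.

\subsection{Admissible derivatives}
Take $R=\Lambda k^s$. By (G2) and the inequality $k^k\leq e^kk!$,
\[
\normm{f}_{k,R}\leq2^k\big(\|A^kf\|+R^k\|f\|\big)\leq C^{k+1}k!^s.
\]
Theorem \ref{thm:weighted} then gives
\begin{equation}\label{eqn:iterates}
\|A^ku\|+\|A^k\dbar u\|+\|A^k\vt u\|\leq C^{k+1}k!^s.
\end{equation}
Since $A$ is tangential and commutes with $\iota$, the form $A^ku$ lies in $\D_q$. Moreover,
\[
\vt A^k=A^k\vt-\sum_{j=1}^k\binom kjF_jA^{k-j},
\]
and the same formula holds for $\dbar$ with $E_j$ in place of $F_j$. From \eqref{eqn:H1}, \eqref{eqn:iterates}, and Lemma \ref{lem:comm}(i), we obtain
\[
\|A^ku\|_1\leq C^{k+1}k!^s+\sum_{j=1}^k\binom kjC^jj!^s\|A^{k-j}u\|_1.
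\]
Because $\binom kjj!^s(k-j)!^s\leq k!^s$, induction yields $\|A^ku\|_1\leq C^{k+1}k!^s$ with a larger $C$. By the trace theorem,
\begin{equation}\label{eqn:trace}
\|A_t^ku\|_b\leq C^{k+1}k!^s\qquad\text{whenever }t=(1,c),\ |c|\leq1.
\end{equation}

\subsection{Regularity of the boundary values}
Regard $t$ as a point of $\R^{2n+1}$. The map $t\mapsto A_t^ku|_{b\Om}$ is a homogeneous polynomial of degree $k$ with values in $L^2(b\Om)$. The coefficients of a polynomial of degree at most $k$ on $\R^{2n}$ are bounded by $C^k$ times its supremum on the unit ball, and by duality the same holds for polynomials with values in a Hilbert space. Let $v(t,p)=(e^{iA_t}u)(p)$ for $p\in b\Om$, and let $\sum_\beta v_\beta(p)t^\beta$ be its Taylor series at $t=0$. The part of degree $k$ is $i^kA_t^ku/k!$, so \eqref{eqn:trace} implies
\begin{equation}\label{eqn:taylor}
\|v_\beta\|_b\leq C^{|\beta|+1}|\beta|!^{s-1}.
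\end{equation}

We have $v(t,p)=H(t,p)\,u(\Phi(t,p))$, where $\Phi(t,\cdot)$ is the time one flow of $X_t$ and $H$ is an invertible matrix. By (G1), $\Phi$ and $H^{-1}$ are of class $G^s$. Work in a small $G^s$ coordinate patch $U$ on $b\Om$. Since the $X_t$ span the tangent space, the implicit function theorem provides a $G^s$ map $\tau(y,p)$ such that $\tau(0,p)=0$ and $\Phi(\tau(y,p),p)=p+y$. Then
\[
u(p+y)=H(\tau(y,p),p)^{-1}\,v(\tau(y,p),p).
\]
Comparing Taylor coefficients at $y=0$ gives
\[
\frac{\p^\gamma u(p)}{\gamma!}=\sum_{|\beta|\leq|\gamma|}b_{\gamma\beta}(p)\,v_\beta(p),
\]
where $b_{\gamma\beta}$ is the coefficient of $y^\gamma$ in $H(\tau,p)^{-1}\tau^\beta$. The Taylor coefficients of $H(\tau,p)^{-1}$ of order $l$ are bounded by $C^{l+1}l!^{s-1}$. Those of $\tau$ vanish for $l=0$ and are bounded by $C^l(l-1)!^{s-1}$ for $l\geq1$. Now $b_{\gamma\beta}$ is a sum of at most $C^{|\gamma|}$ products of such coefficients, and a product of factorials is at most the factorial of the sum. Hence
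\[
|b_{\gamma\beta}|\leq C^{|\gamma|+1}(|\gamma|-|\beta|)!^{s-1}.
\]
With \eqref{eqn:taylor}, this shows that $\|\p^\gamma u\|_{L^2(U)}\leq C^{|\gamma|+1}|\gamma|!^s$. Therefore $u|_{b\Om}\in G^s(b\Om)$.

The coefficients of $u$ satisfy $\Delta u=-4f$, so $u\in G^s_{0,q}(\Omb)$ by (G3). This proves (1). Statements (2) and (3) follow by differentiating $u$ and using $P_{q-1}=I-S_q\dbar$.

\subsection{Biholomorphic mappings}
Let $\Psi:\Om\to\Om'$ be a biholomorphism as in (4), and let $K_\Om$ and $K_{\Om'}$ be the Bergman kernels. Each $K_\Om(\cdot,a)$ is the Bergman projection of a compactly supported $G^s$ function that is radial about $a$. By (3), it lies in $G^s(\Omb)$, and the same applies to $\Om'$.

Both domains satisfy Condition R by \cite{BoSt91}. Under that condition, Bell and Ligocka \cite{BeLi80} proved that $\Psi$ extends to a $C^\infty$ diffeomorphism of the closures. They also proved that for each $p'\in b\Om'$ there are $a_0,\dots,a_n\in\Om'$ so that $K_{\Om'}(p',a_0)\neq0$ and the map
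\[
\Theta=\big(K_{\Om'}(\cdot,a_j)/K_{\Om'}(\cdot,a_0)\big)_{j=1}^n
\]
has nonzero Jacobian at $p'$. By the transformation law for the kernel, the components of $\Theta\circ\Psi$ are constant multiples of $K_\Om(\cdot,\Psi^{-1}a_j)/K_\Om(\cdot,\Psi^{-1}a_0)$, and this denominator does not vanish at $\Psi^{-1}(p')$. Thus $\Theta$ and $\Theta\circ\Psi$ are $G^s$ up to the boundary near $p'$ and $\Psi^{-1}(p')$, respectively. By (G1), so is $\Psi$. The argument is symmetric in the two domains, and (4) follows. \qed

\section{Examples}\label{sec:examples}

We now prove Theorem \ref{thm:sharp}. Functions of $w$ alone form a weighted Bergman space on the unit disc $\mathbb D$. We show that a Gram matrix associated with this space has a cokernel when it acts on rapidly decaying sequences. The notation of this section is independent of Sections \ref{sec:fields}--\ref{sec:main}. Set
\[
\gamma=\frac{m-1}{2m},\qquad \sigma=1-\gamma=\frac{m+1}{2m}.
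\]

\subsection{The geometry of $\Om_m$}
Let $x_0\in(0,1)$ solve $(1-x/2)^2=x^m$. The slice of $\Om_m$ over a point with $|z|^2=x$ is empty for $x\geq x_0$. For $0\leq x<x_0$, it is the disc
\[
D_x=\{|w-x/2|<\varrho(x)\},\qquad \varrho(x)^2=(1-x/2)^2-x^m.
\]
These discs decrease with $x$, $D_0=\mathbb D$, and $D_x\Subset\mathbb D$ for $x>0$. On $b\Om_m$, the $w$-derivative of the defining polynomial vanishes only when $x=x_0$ and $w=x_0/2$, and the $z$-derivative is nonzero there. Thus the boundary is real analytic.

The binomial series gives
\[
\frac x2+\varrho(x)=1-\sum_{l\geq1}c_l\,x^{ml}\Big(1-\frac x2\Big)^{1-2l},\qquad c_l>0.
\]
The sum is a power series in $x$ with nonnegative coefficients. Hence $\frac\lambda2|z|^2+\varrho(|z|^2)$ is concave in $z$ for every $\lambda\leq1$. Over the disc $|z|^2<x_0$, the domain is the intersection of the sets
\[
\Rre(\bar\xi w)<\tfrac12(\Rre\xi)|z|^2+\varrho(|z|^2),\qquad|\xi|=1,
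\]
so $\Om_m$ is convex.

For $w\in\mathbb D$, let $\delta=1-|w|^2$, and let $\mu=\mu(w)>0$ solve $\mu^m+(1-\Rre w)\mu=\delta$. Then $\Om_m=\{w\in\mathbb D,\ |z|^2<\mu(w)\}$, and $w\in D_x$ exactly when $x<\mu(w)$. Since $|1-w|^2=2(1-\Rre w)-\delta$,
\begin{equation}\label{eqn:weight}
\tfrac12|1-w|^2\mu=\delta-\big(\mu^m+\tfrac12\delta\mu\big).
\end{equation}

\subsection{The Gram matrix}
The functions $e_j=n_jw^j$, where $n_j^2=(j+1)(j+2)/\pi$, are orthonormal in $L^2(\mathbb D,\delta\,dA)$. For $j,k\geq0$, define
\[
M_{jk}=\int_{\mathbb D}e_k\bar e_j\big(\mu^m+\tfrac12\delta\mu\big)\,dA.
\]
By \eqref{eqn:weight}, $I-M$ is the Gram matrix of the $e_j$ for the weight $\frac12|1-w|^2\mu$. This weight is positive and at most $\delta$, so $I-M$ is bounded and injective on $\ell^2$.

\begin{lemma}\label{lem:matrix}
Write $\nu=j+k+2$. For every $L>0$,
\begin{equation}\label{eqn:decay}
|M_{jk}|\leq C_L\,\nu^{-\gamma}\exp\big(-L|j-k|\nu^{-\gamma}\big).
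\end{equation}
If $j\to\infty$ and $(k-j)j^{-\gamma}\to\lambda\in\R$, then $j^\gamma M_{jk}$ converges to
\[
\kappa(\lambda)=\int_0^\infty my^{m-1}e^{-y^m}\,\frac{e^{-\lambda^2/(2y)}}{\sqrt{2\pi y}}\,dy.
\]
\end{lemma}

\begin{proof}
Let $J_{jk}(x)=\int_{D_x}w^k\bar w^j\,dA$. By Fubini's theorem,
\begin{equation}\label{eqn:layers}
M_{jk}=n_jn_k\int_0^{x_0}\Big(mx^{m-1}J_{jk}(x)+\tfrac12\big(J_{jk}(x)-J_{j+1,k+1}(x)\big)\Big)\,dx.
\end{equation}
We may assume that $\nu$ is large in terms of $L$. Fix a small $x_1>0$. The range $x\geq x_1$ contributes $O(\nu^2e^{-c\nu})$. This is negligible for both assertions, because $|j-k|\nu^{-\gamma}\leq\nu^{1-\gamma}$.

For $x\leq x_1$, write $D_x=\{|w|<e^{-b(\theta,x)}\}$ with $\theta=\arg w$. Then
\begin{equation}\label{eqn:polar}
J_{jk}(x)=\frac1\nu\int_{-\pi}^\pi e^{i(k-j)\theta}e^{-\nu b(\theta,x)}\,d\theta.
\end{equation}
With $p=x(1-\cos\theta)$ and $p'=x^m$, the number $Y=e^{-b}$ solves
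\[
(Y-1)(Y+1-x)+pY+p'=0.
\]
By the implicit function theorem, $b$ is holomorphic in $(x,p,p')$ near the origin and vanishes when $p=p'=0$. Thus $b$ is holomorphic and $2\pi$-periodic in $\theta$ on the strip $|\Imm\theta|\leq1$, and for $|\Rre\theta|\leq\pi$,
\begin{equation}\label{eqn:b}
b=\tfrac12x(1-\cos\theta)+\tfrac12x^m+O\big(x^2|\theta|^2+x^{m+1}\big).
\end{equation}
If $\theta=\xi+i\eta$ and $x_1$ is small enough, it follows that
\[
\Rre b\geq c(x\xi^2+x^m)-x\eta^2,\qquad |b|\leq C(x|\theta|^2+x^m).
\]

Move the contour in \eqref{eqn:polar} to $\eta=\pm L\nu^{-\gamma}$, with the sign of $k-j$, and put $y=\nu^{1/m}x$. Since $2\gamma=1-1/m$, we have
\[
\nu\Rre b\geq c\nu^{2\gamma}y\xi^2+cy^m-L^2y.
\]
Integration in $\xi$ gives
\[
|J_{jk}(x)|\leq C\nu^{-1-\gamma}\,y^{-1/2}e^{L^2y-cy^m}\exp\big(-L|j-k|\nu^{-\gamma}\big).
\]
We also have
\[
\Big|\frac{e^{-\nu b}}{\nu}-\frac{e^{-(\nu+2)b}}{\nu+2}\Big|\leq C\nu^{-2}(1+\nu|b|)\,|e^{-\nu b}|.
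\]
Hence $J_{jk}-J_{j+1,k+1}$ obeys the bound for $J_{jk}$ with an extra factor $C_L\nu^{-1}(1+y^m)$. Now integrate in $x$, using $n_jn_k\leq\nu^2$ and $m\geq2$. The first term in \eqref{eqn:layers} satisfies \eqref{eqn:decay}, and the second satisfies it with an extra factor $\nu^{-1/m}$.

Only the first term can contribute to the limit. In it, keep $\theta$ real and substitute $x=j^{-1/m}y$ and $\theta=j^{-\gamma}\xi$. We have $\nu\sim2j$ and $n_jn_k\sim j^2/\pi$, while $\nu b\to y\xi^2/2+y^m$ by \eqref{eqn:b}. Dominated convergence gives
\[
j^\gamma M_{jk}\longrightarrow\frac1{2\pi}\int_0^\infty\!\!\int_\R my^{m-1}e^{i\lambda\xi-y\xi^2/2-y^m}\,d\xi\,dy=\kappa(\lambda).\qedhere
\]
\end{proof}

Let $t_j=j^\sigma/\sigma$. For $h>0$, let $\ell^2_h$ be the space of sequences with $\sum_je^{2ht_j}|a_j|^2<\infty$.

\begin{prop}\label{prop:index}
There is an $h>0$ so that $I-M$ is bounded on $\ell^2_h$ and has closed range of codimension at least $2$.
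\end{prop}

\begin{proof}
The function $\kappa$ is even and continuous, and it decays faster than every exponential. For $\zeta\in\C$, an integration by parts in $y$ shows that
\[
\Sigma(\zeta):=1-\int_\R\kappa(\lambda)e^{i\lambda\zeta}\,d\lambda=\frac{\zeta^2}2\,\phi\Big(\frac{\zeta^2}2\Big),
\qquad \phi(\tau)=\int_0^\infty e^{-\tau y-y^m}\,dy.
\]
The entire function $\phi$ has finite order, and $\phi(\tau)\sim1/\tau$ as $\tau\to+\infty$. It is therefore not the exponential of a polynomial, and by Hadamard's theorem it has a zero. Since $\phi(0)\neq0$, the function $\Sigma$ has at least four zeros, counted with multiplicity.

By the Riemann--Lebesgue lemma, $\Sigma\to1$ as $|\Rre\zeta|\to\infty$, uniformly in each horizontal strip. We can thus choose $h$ so that $\Sigma$ has no zeros on the lines $\Imm\zeta=\pm h$ and has $Z\geq4$ zeros between them. As $\Sigma$ is even, the argument principle shows that the curve $\xi\mapsto\Sigma(\xi-ih)$ has winding number $Z/2$.

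Let $\mathcal C$ be the operator on $L^2(0,\infty)$ with kernel $e^{h(t-t')}\kappa(t-t')$. Krein's theorem \cite{Kre58} states that the identity minus a Wiener--Hopf operator with integrable kernel is Fredholm if its symbol does not vanish, and that its index is minus the winding number of the symbol. Here the symbol is $\Sigma(\xi-ih)$. Thus $I-\mathcal C$ is Fredholm, and its index has absolute value $Z/2\geq2$.

To compare $M$ with $\mathcal C$, let $I_j=[t_j,t_{j+1})$. The lengths $|I_j|$ are bounded, and
\[
|I_j|\geq(j+1)^{-\gamma},\qquad|I_j|\sim j^{-\gamma},\qquad|t_j-t_k|\leq C|j-k|\nu^{-\gamma}.
\]
The map $(a_j)\mapsto\sum_je^{ht_j}a_j|I_j|^{-1/2}\mathbf 1_{I_j}$ identifies $\ell^2_h$ isometrically with a space of step functions in $L^2(0,\infty)$. Extended by zero on the orthogonal complement of this space, $M$ becomes the integral operator $\mathcal M$ with kernel
\[
e^{h(t_j-t_k)}\big(|I_j||I_k|\big)^{-1/2}M_{jk},\qquad(t,t')\in I_j\times I_k.
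\]
By \eqref{eqn:decay} with $L$ large, this kernel is $O(e^{-|t-t'|})$, so $M$ is bounded on $\ell^2_h$. The kernel of $\mathcal M-\mathcal C$ is also $O(e^{-|t-t'|})$. By the second part of Lemma \ref{lem:matrix}, it tends to zero as $t\to\infty$, uniformly for bounded $t-t'$. Its restriction to $t\leq N$ defines a Hilbert--Schmidt operator, and by Schur's test the remainder has norm tending to zero as $N\to\infty$. Hence $\mathcal M-\mathcal C$ is compact.

It follows that $I-M$ is Fredholm on $\ell^2_h$, with an index of absolute value at least $2$. It is injective because $\ell^2_h\subset\ell^2$, so its range has codimension at least $2$.
\end{proof}

\subsection{Failure of Gevrey regularity}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Choose a real radial function $\psi$ with integral $1$ that is supported in a small ball about $0\in\Om_m$ and belongs to $G^s$ for all $s>1$. For $l\geq0$, let
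\[
f_l=\frac{(-1)^l}{l!}\frac{\p^l\psi}{\p\bar w^l},\qquad g_l=P_0f_l.
\]
Both $f_l$ and $\Om_m$ are invariant under rotations of $z$, so $g_l$ is a holomorphic function of $w$ alone. By the mean value property,
\begin{equation}\label{eqn:dual}
\pi\int_{\mathbb D}g_l\,\bar w^j\mu\,dA=(g_l,w^j)=(f_l,w^j)=\begin{cases}1&\text{if }j=l,\\0&\text{if }j\neq l.\end{cases}
\end{equation}

Suppose that every $g_l$ belongs to $G^{s_l}(\overline{\Om_m})$ for some $s_l<1/\sigma$. Restricting to the circle $z=0$, $|w|=1$, we see that the Taylor coefficients of any finite sum $g=\sum_lc_lg_l$ are $O(\exp(-j^{\sigma'}))$ for some $\sigma'>\sigma$. Assume that $g(1)=0$. Up to sign, the Taylor coefficients of $g/(1-w)$ are then the tails of the series for $g(1)$. Hence $g/(1-w)=\sum_ka_ke_k$ with $a\in\ell^2_h$, where $h$ is as in Proposition \ref{prop:index}. By \eqref{eqn:weight} and \eqref{eqn:dual},
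\[
\big((I-M)a\big)_j=\frac{n_j}2\int_{\mathbb D}g\,(\bar w^j-\bar w^{j+1})\,\mu\,dA=\frac{n_j}{2\pi}(c_j-c_{j+1}).
\]

The right-hand side runs through all finitely supported sequences as $(c_l)$ does, and $g(1)=0$ is a single linear condition on $(c_l)$. Thus the range of $I-M$ on $\ell^2_h$ contains a subspace of codimension at most one of the finitely supported sequences. These sequences are dense and the range is closed, so the range has codimension at most one. This contradicts Proposition \ref{prop:index}.

Therefore some $g_l=P_0f_l$ belongs to no class $G^s(\overline{\Om_m})$ with $s<1/\sigma=2m/(m+1)$. The assertion about $N_1$ follows from $P_0f_l=f_l-\dbars N_1\dbar f_l$.
\end{proof}

\end{document}
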